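\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\m}{\mathfrak{m}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{A recognition theorem for $\PSL_2$ among groups of finite Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Cherlin--Zilber conjecture predicts that an infinite simple group of finite Morley rank is algebraic. It is known for groups with an infinite elementary abelian 2-subgroup \cite{ABC}. The other simple groups with involutions have \emph{odd type}. Their study has relied on two auxiliary hypotheses: tameness, which excludes bad fields, and the $K^*$ hypothesis, which requires proper simple sections to be algebraic.

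Burdges \cite{Bu04} used signalizer functors to remove tameness from Borovik's trichotomy theorem. Burdges and Cherlin later weakened the $K^*$ hypothesis in Pr\"ufer rank at least two, at the cost of restricting the automorphisms of simple sections without involutions \cite{BC22,Ch24}. Signalizer functor theory needs 2-rank at least three. So it does not reach $\PSL_2$, the group from which the others are built.

For $\PSL_2$ one wants an analog of the Gorenstein--Walter theorem: a simple group with the Sylow 2-subgroup of $\PSL_2(\mathbb C)$ should be $\PSL_2(K)$. Cherlin and Jaligot \cite{CJ04} studied tame minimal simple groups, and Deloro and Jaligot \cite{DJ16} studied groups whose local subgroups are solvable. Both analyses stop at a configuration in which the connected centralizer of an involution is abelian. That configuration led to the $A_1$-conjecture of Deloro and Wiscons \cite{DW20}.

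We prove the following theorem, which assumes neither tameness nor anything about simple sections. The centralizer may be non-solvable. We write $\sigma(G)$ for the solvable radical.

\begin{maintheorem}
Let $G$ be a connected group of finite Morley rank with Sylow 2-subgroup $S\rtimes\langle w\rangle$, where $S\cong\mathbb Z(2^\infty)$ and $w$ is an involution inverting $S$. Let $i$ be the involution of $S$, and suppose that $S$ is central in $C_G^\circ(i)$. Then
\[ G/\sigma(G)\cong\PSL_2(K)\times D, \]
where $K$ is a definable algebraically closed field of characteristic not 2 and $D$ has no involutions. In particular, if $G$ is simple then $G\cong\PSL_2(K)$.
\end{maintheorem}

Because $S$ is assumed central, this falls short of a full Gorenstein--Walter theorem.

The case of an abelian centralizer starts the induction and provides a root subgroup $A$. Our real task is to pass from there to an arbitrary centralizer, by proving that the conjugates of $A$ under $C_G^\circ(i)$ commute. A short argument with involutions does this when $C_G^\circ(i)$ centralizes the whole multiplicative group acting on $A$. Over a bad field, the definable hull of $S$ can be much smaller than that multiplicative group, and closing this gap is the main difficulty.

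Section~\ref{secCG} collects facts about centralizers and constructs $A$. Section~\ref{secU} proves the commutation criterion, and \S\ref{secI} identifies $G$ once the conjugates of $A$ commute. Bad fields are handled in \S\ref{secM}, which completes the proof. Consequences appear in \S\ref{secApp}, and the abelian case is proved in the appendix.

Several tools are borrowed. The map $\zeta$ in Lemma~\ref{generic} comes from \cite{BBC}. Section~\ref{secI} uses Hua's identity as in the theory of Moufang sets \cite{DMW}, where Gr\"uninger \cite{Gr} has exploited finite dimensionality to a similar end. The geometry in the appendix is Bachmann's \cite{Ba}, versions of which are used in \cite{BN,Fr,DW20}.

\section{Centralizers and Generation}\label{secCG}

We work in a saturated structure of finite Morley rank, and definable means interpretable. Genericity is understood over the parameters fixed so far. We write $g^h=h^{-1}gh$, and $d(X)$ for the definable hull of $X$.

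\begin{fact}[\cite{BN,ABC}]\label{basic}
Let $H$ be a group of finite Morley rank.
\begin{enumerate}
\item Each $d(g)$ is the direct product of a divisible group and a finite cyclic group. If $H$ has no involutions, then $g$ has a unique square root, and it lies in $d(g)$.
\item The Sylow 2-subgroups of $H$ are conjugate, and map onto those of any definable quotient.
\item A 2-torus $S\le H$ has $N_H(S)/C_H(S)$ finite, and centralizes any definable elementary abelian 2-subgroup which it normalizes.
\item A subgroup generated by definable connected subgroups is definable and connected, and finitely many of them generate it. If $B\le H$ is definable and connected and $X\subseteq H$, then $[X,B]$ is definable, connected, and boundedly generated by commutators.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{BC09,AB08}]\label{toral}
In a connected group of finite Morley rank with no infinite elementary abelian 2-subgroup, every 2-element lies in a 2-torus, and centralizers of 2-tori are connected.
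\end{fact}

\begin{fact}[\cite{CR,Po87,Po01}]\label{rings}
A commutative ring of finite Morley rank with connected additive group is a finite product of Artinian local rings with algebraically closed residue fields. Let $K$ be an infinite field of finite Morley rank. Every proper definable subgroup of $\PSL_2(K)$ is solvable-by-finite. In characteristic zero, $K^+$ has no proper non-zero definable subgroup.
\end{fact}

Let $p$ and $q$ be involutions. Any involution of $d(pq)$ commutes with $p$ and $q$ and differs from both. If $d(pq)$ has no involution, then the involution $p(pq)^{1/2}$ exchanges $p$ and $q$. Consequently, centralizers of involutions map onto centralizers modulo a definable normal subgroup without involutions.

\begin{definition}
A \emph{CD-group} (for centrally dihedral) is a group satisfying the hypotheses of the Main Theorem.
\end{definition}

\subsection{Involutions}

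Fix a CD-group $G$, and put $C=C_G^\circ(i)$. By Facts~\ref{basic} and~\ref{toral}, the involutions of $G$ form one conjugacy class $I$, and
\[ C=C_G(S),\qquad C_G(i)=N_G(S)=C\rtimes\langle w\rangle. \]
The 2-elements of $C$ lie in $S$. The involutions other than $i$ which commute with $i$ form the class $J=w^C$. For $p\in I$ we write $S_p$, $C_p$, $J_p$ for the corresponding conjugates of $S$, $C$, $J$.

A definable connected subgroup containing $S$ and an element inverting $S$ is again a CD-group. So is a quotient of $G$ by a definable normal subgroup without involutions.

Put
\[ L=d(S\cup S_w),\qquad Q=C_G(L)=C\cap C_w. \]
The group $Q$ has no involutions. Since $i$ inverts $S_w$, we have $C_C(w)=\langle i\rangle\times Q$.

\begin{lemma}\label{polar}
Every $c\in C$ can be written as $c=qk$, with $q\in Q$ and with $k\in d(c^{-1}c^w)S$ inverted by $w$. In particular $c^w=qc^{-1}q$.
\end{lemma}

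\begin{proof}
The element $\tau=c^{-1}c^w$ is inverted by $w$. The 2-elements of $d(\tau)$ lie in $S$, so $\tau=k^{-2}$ for some $k\in d(\tau)S$. Then $w$ inverts $k$ and centralizes $ck^{-1}$. Replacing $k$ by $ki$ if necessary, we get $ck^{-1}\in Q$.
\end{proof}

Note that the elements of $C$ inverted by $w$ are exactly those of $wJ$.

\begin{lemma}\label{hull}
If $c\in C$ has the same type as $cs$ for every $s\in S$, then $S\le d(c)$.
\end{lemma}

\begin{proof}
Otherwise $d(c^N)$ has no involution for some $N\ge1$, and the same holds for $d((cs)^N)$. These two groups commute, so their product has no involution. The product contains $s^N$. Thus $S$ has finite exponent, which is absurd.
\end{proof}

Suppose that $p,q\in I$ and that $d(pq)$ contains some $S_z$. An involution commuting with both $p$ and $q$ then lies in $C_z$, so $J_p\cap J_q=\{z\}$. In this situation we write $z=p\times q$.

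\begin{lemma}\label{generic}
Let $n=\rk(J)$. Then $\rk(I)=2n$. If $z$ is generic in $I$, and $p,q$ are independent and generic in $J_z$ over $z$, then $z=p\times q$ and $(p,q)$ is generic in $I^2$.
\end{lemma}

\begin{proof}
Let $g$ be generic in $G$. If $d(i^gi)$ has no involution, then $\zeta(g)=g(i^gi)^{1/2}$ lies in $C_G(i)$, and $\zeta(wg)=w\zeta(g)$. So exactly one of $\zeta(g)$ and $\zeta(wg)$ lies in $C$, although $g$ and $wg$ have the same type. This is impossible. Hence a generic pair of involutions lies in some $J_z$, and $2\rk(I)\le\rk(I)+2n$.

Conversely, if $p,q$ are independent and generic in $J$, then so are $p,qs$ for each $s\in S$. By Lemma~\ref{hull}, $i=p\times q$. So the triple in the statement is determined by $(p,q)$, and $\rk(I)+2n\le2\rk(I)$.
\end{proof}

\subsection{Root groups}

The CD-group $L$ is perfect, since $S=[S,w]$ and $S_w=[S_w,i]$. Hence $L/Z(L)$ is centerless. Theorem~\ref{base} of the appendix, which uses only the three lemmas above, gives a definable isomorphism
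\[ L/Z(L)\cong\PGL_2(R). \]
Here $R$ is a connected commutative Artinian local ring with maximal ideal $\m$, and $K=R/\m$ is algebraically closed of characteristic not 2. The group $C\cap L$ maps onto the diagonal group $R^*$, the involution $w$ maps to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and the image of $d(S)$ generates $R$ additively.

\begin{lemma}\label{bilinear}
Let $b$ be a biadditive map from a pair of $R$-modules to an abelian group. If $b(ru,rv)=b(u,v)$ for all $r\in R^*$, then $b=0$. The same holds over any infinite field.
\end{lemma}

\begin{proof}
We have $b(ru,v)=b(u,r^{-1}v)$. So $b(u,cv)=0$ for $c=(r+1)^{-1}-r^{-1}-1$, and we may choose $r$ so that $r$, $r+1$ and $c$ are units.
\end{proof}

Applied to commutators, the lemma shows that the preimage $\tilde A$ in $L$ of the upper unipotent group is abelian. Then $A=[\tilde A,i]$ maps isomorphically onto that group. Thus $A$ is a free $R$-module of rank one, inverted by $i$. Let $e\in A$ correspond to $1$. We have $L=\langle A,A^w\rangle$. Also
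\begin{equation}\label{cube} (ew)^3=1, \end{equation}
because this element lies in $Z(L)$ and is inverted by $i$.

\begin{lemma}\label{stab}
$C_C(e)=Q$. Hence $\rk(e^C)=n$.
\end{lemma}

\begin{proof}
If $c\in C$ centralizes $e$, then so does $c^w=qc^{-1}q$. So $c$ centralizes $e^w$, and hence $w=ee^we$. Thus $c\in\langle i\rangle Q$, and $i$ inverts $e$.
\end{proof}

For $x=w^c\in J$, where $c\in C$, put $L_x=L^c$, $Q_x=Q^c$ and $A_x=A^c$. These groups, and the $R$-module structure of $A_x$, depend only on $x$. Let $N_x$ consist of the elements of $C$ which act on $A_x$ as scalars, and let
\[ \theta_x:N_x\to R^* \]
record the scalar. By Lemma~\ref{stab}, $\ker\theta_x=Q_x$ and $N_x=(C\cap L_x)Q_x$. Lemma~\ref{polar}, applied in $L_x$, shows that each fiber $\theta_x^{-1}(r)$ contains an element $\kappa_x(r)\in L_x$ inverted by $x$. It is the only element of the fiber inverted by $x$, because $Q_x$ centralizes $L_x$ and has no involutions.

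We do not yet know that $\kappa_x(r)$ is central in $C$. The next lemma is a substitute.

\begin{lemma}\label{beta}
Let $x,m\in J$, let $y=x^m$, and let $r\in R^*$. There is $\beta\in N_x\cap N_y$, inverted by $m$, with $\theta_x(\beta)=\theta_y(\beta)=r$.
\end{lemma}

\begin{proof}
We may take $x=w$. Put $k=wm$ and $h=\kappa_w(r)$, so that $y=w^k$. The involution $wh$ lies in $J\cap L$, so $Q_{wh}=Q$. Lemma~\ref{polar}, applied with $wh$ in place of $w$, gives $q\in Q$ with
\[ (k^{-1})^h=k^{wh}=qk^{-1}q. \]
This rearranges to $(hq^{-1})^k=hq$. Let $\beta$ be the common value. It lies in $hQ\cap(hQ)^k$, and $\beta^m=(h^{-1}q)^k=\beta^{-1}$.
\end{proof}

\section{Unipotence}\label{secU}

In an algebraic group, subgroups of the same non-zero weight for a torus generate a unipotent group. We prove a version of this which needs no solvability assumption.

Let $H$ be a connected group of finite Morley rank whose Sylow 2-subgroup is either $S\cong\mathbb Z(2^\infty)$ or $S\rtimes\langle w\rangle$ as above. Let $i$ be the involution of $S$.

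\begin{definition}
A \emph{weight} on $H$ is a definable surjective homomorphism $\chi:F\to K^*$, where $K$ is a definable field, such that:
\begin{enumerate}
\item $F$ is a connected abelian normal subgroup of $C_H(i)$ containing $S$, and $\chi$ is injective on $S$;
\item for $c\in C_H(i)$, we have $\chi(f^c)=\chi(f)$ or $\chi(f^c)=\chi(f)^{-1}$, according as $c$ centralizes or inverts $S$.
\end{enumerate}
A \emph{$\chi$-line} is a definable copy of $K^+$ on which $F$ acts through $\chi$. A \emph{$\chi$-group} is an abelian subgroup of $H$ with a finite definable $F$-invariant series whose factors are $\chi$-lines.
\end{definition}

A $\chi$-group has no involutions and is inverted by $i$. A weight passes to definable connected subgroups containing $F$. It also passes to $H/N$, if $N$ is a definable normal subgroup without involutions and $N\cap F\le\ker\chi$.

\begin{lemma}\label{lines}
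Any two $\chi$-lines $B,B'\le H$ commute.
\end{lemma}

\begin{proof}
We may assume that $H=\langle B,B',F\rangle$ and $B\ne B'$. Then $\ker\chi$ is central, and by Lemma~\ref{bilinear} we may factor it out. So we identify $F$ with $K^*$.

Fix non-trivial $a\in B$ and $a'\in B'$, and write $ca$ for the multiple of $a$ by $c\in K$. For $c\in K$ and $t\in F$, put
\[ \gamma(c)=(ca)^{-1}(ca'),\qquad \tau(t)=(t^a)^{-1}t^{a'}. \]
Direct computation gives, for $s,t\in F$,
\begin{equation}\label{curve}
\tau(t)=\gamma(1-t),\qquad \gamma(c)^s=\gamma(sc),\qquad \tau(ts)=\tau(t)^{s^a}\tau(s).
\end{equation}
Call an involution $m$ a \emph{midpoint} if $(t^a)^m=t^{a'}$ for all $t\in F$. A midpoint inverts every $\tau(t)$, and hence every $\gamma(c)$ with $c\ne1$.

\emph{Case 1: $S$ is a Sylow 2-subgroup of $H$.} Distinct involutions do not commute, so $d(pq)$ has no involution for any involutions $p,q$. Some involution $m$ therefore exchanges $i^a$ and $i^{a'}$. It is a midpoint, since $C_H(i)$ centralizes $F$.

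Take $c\ne0,\pm1$. Then $\gamma(\pm c)^{mi}=\gamma(\mp c)^{-1}$, so $(mi)^2$ centralizes $\gamma(c)$. Since $mi\in d((mi)^2)$, so does $mi$. Thus $\gamma(-c)^{-1}=\gamma(c)$, which says that $ca$ and $ca'$ commute. As $a$ and $a'$ were arbitrary, this case is done.

\emph{Case 2: $H$ is a CD-group.} We derive a contradiction. Let $H_0$ be generated by the $\gamma(c)$. By \eqref{curve} it is normalized by $F$ and $F^a$, hence by $B$. As $B'\le BH_0$, it is normal in $H$. The group $F$ is inverted in $H$, so $F\le H'\le BH_0$. Therefore $H/H_0$ is abelian, and $B=[B,F]\le H_0$. It follows that $H=H_0$ and that $H$ is perfect. The center of $H$ has no involutions, and after factoring it out we may assume that $Z(H)=1$. The two lines remain distinct, since $H$ is not solvable.

Put $\pi(t,t')=\tau(t)\tau(t')^{-1}$. Conjugation by $s^a$ sends $\pi(t,t')$ to $\pi(ts,t's)$. Conjugation by $s\in F$ applies the map $t\mapsto1-s(1-t)$ to both arguments, whenever the results are non-zero. We claim that
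\begin{equation}\label{faithful}
\text{only $1$ centralizes $\pi(t,t')$ for all $t,t'$ outside a finite set.}
\end{equation}
The elements with this property form a group normalized by $F$ and $F^a$. By the chain condition on centralizers, one finite set works for all of them. Conjugating by $F^a$, we see that they centralize every $\pi(t,1)=\tau(t)$. Conjugating by $F$, we see that they centralize $H_0=H$. This proves \eqref{faithful}.

If $m$ were a midpoint, then each $mm^s$ with $s\in F$ would centralize almost all $\tau(t)$. By \eqref{faithful}, $m$ would centralize $F$. Then $m=i$ and $a'=a^{-1}$, contrary to $B\ne B'$. So there is no midpoint.

If $d(i^ai^{a'})$ contains an involution $z$, then $z$ inverts both $F^a$ and $F^{a'}$, and $\tau(t)^z=\tau(t^{-1})$. Otherwise some involution $z$ exchanges $i^a$ and $i^{a'}$. As it is not a midpoint, $(t^a)^z=(t^{-1})^{a'}$, and $\tau(t)^z=\tau(t^{-1})^{-1}$.

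In both cases $F^a$, $F$ and $F^z$ act on the arguments of $\pi$, with finitely many exceptions for each element, as the tori of $\PGL_2(K)$ fixing $\{0,\infty\}$, $\{1,\infty\}$ and $\{1,0\}$ respectively. These tori generate $\PGL_2(K)$ in boundedly many steps. By \eqref{faithful}, every relation among them holds in $H$. So $L_1=\langle F^a,F,F^z\rangle$ is definably isomorphic to $\PGL_2(K)$. Its root groups relative to $F$ are $B$ and the derived group $B^-$ of $\langle F,F^z\rangle$. By symmetry, $L_2=\langle F^{a'},F,F^z\rangle$ is a copy of $\PGL_2(K)$ with root groups $B'$ and $B^-$.

Apply \S\ref{secCG} to $H$. By Fact~\ref{rings}, both $L_1$ and $L_2$ have the form $L_x$. So $L_2=L_1^c$ for some $c\in C_H^\circ(i)$, and $c$ centralizes $F$. The $F$-modules $B'$ and $B^-$ are not isomorphic, because inversion in $K$ is not additive. Hence $c$ normalizes $B^-$. After multiplying $c$ by an element of $F$, we may assume that it fixes a non-trivial element of $B^-$. By Lemma~\ref{stab}, $c$ centralizes $L_1$. Thus $L_1=L_2$ and $B=B'$, a contradiction.
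\end{proof}

\begin{theorem}\label{commute}
Any two $\chi$-groups $B,B'\le H$ commute.
\end{theorem}

\begin{proof}
We use induction on the sum of their lengths. By Lemma~\ref{lines} and symmetry, we may assume that $B$ properly contains a $\chi$-line $B_0$. By induction $B_0$ commutes with $B'$, so it is central in $\langle B,B'\rangle$. Induction in $\langle B,B',F\rangle/B_0$ now gives $[B,B']\le B_0$. For $a\in B$ and $a'\in B'$ it follows that
\[ [a,a']^i=[a^{-1},a'^{-1}]=[a,a']. \]
Since $i$ inverts $B_0$, this commutator is trivial.
\end{proof}

\section{Inversion}\label{secI}

Throughout this section $G$ is a CD-group satisfying
\[ \text{the groups $A_x$, for $x\in J$, commute with one another.} \tag{$*$} \]
Let $U$ be the abelian group which they generate. We write it additively. It is a finite sum of groups $A_x$, has no involutions, and is inverted by $i$. The group ring of $d(S)$ acts on every $A_x$ through the same surjection onto $R$. So $U$ is a definable finitely generated $R$-module on which $C$ acts linearly. Put $\bar U=U/\m U$ and $U^\times=e^C$.

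Let $Y$ be the space of right cosets of $P=CU^w$.

\begin{lemma}\label{cell}
The map $a\mapsto Pa$ identifies $U$ with a generic subset of $Y$, and $U^\times$ is generic in $U$.
\end{lemma}

\begin{proof}
The group $U\cap U^w$ is centralized by $\langle A,A^w\rangle=L$ and inverted by $i$, so it is trivial. If $a\in U\cap P$, then $[a,i]\in U\cap U^w$, so $a$ is trivial. Hence $\rk(U)\le\rk(Y)=2n-\rk(U)$. On the other hand, $\rk(U^\times)=n$ by Lemma~\ref{stab}.
\end{proof}

It follows that $U$, $C$ and $w$ generate $G$. On $U\subseteq Y$, the group $U$ acts by translations and $C$ by conjugation. For $a=e^c\in U^\times$, put
\[ a^*=e^{c^w},\qquad h_a=ww^c\in C. \]
These are well defined by Lemma~\ref{stab}. For $r\in R^*$, a computation in $\PGL_2(R)$ shows that $w$ sends the point $re$ to $-r^{-1}e$. So $w$ sends $a$ to $-a^*$, and $(ra)^*=r^{-1}a^*$. We also regard $h_a$ as an endomorphism of $U$, written on the right.

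\begin{lemma}\label{hua}
If $a,b,a+b\in U^\times$, then
\[ (a+b)^*(h_a-h_b)=a-b. \]
Moreover $h_{ra}=r^2h_a$ on $U$, for all $a\in U^\times$ and $r\in R^*$.
\end{lemma}

\begin{proof}
Write $t_a$ for $a$ viewed as an element of $G$. By \eqref{cube}, $wt_ew=t_{-e}wt_{-e}$. Conjugating by $c^w$, where $a=e^c$, gives
\[ wt_aw=t_{-a^*}\,w\,h_a^{-1}\,t_{-a^*}. \]
Applying both sides to the point $-b^*$ yields
\begin{equation}\label{huaeq} (-a^*-b^*)\cdot w=a-(a+b)^*h_a. \end{equation}
The left side is symmetric in $a$ and $b$, which proves the first formula.

Now take $b$ generic over $a,r$. The left side of \eqref{huaeq} is then $(a^*+b^*)^*$, which is multiplied by $r$ when $a$ and $b$ are. So $h_{ra}$ and $r^2h_a$ agree on the generic element $(a+b)^*$, and therefore on $U$.
\end{proof}

Let $\bar C$ be the image of $C$ in $\GL(\bar U)$. Let $\Gamma$ be the largest connected algebraic subgroup of $\GL(\bar U)$ contained in $\bar C$. It is normal in $\bar C$.

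\begin{proposition}\label{eigen}
The group $\Gamma$ contains the image of $xy$ for all $x,y\in J$. It is the direct product of the scalars and a unipotent group $\Gamma_u$.
\end{proposition}

\begin{proof}
Let $\ell=\dim\bar U$. Take $a,b,b_1,\dots,b_\ell\in U$ and $t\in R$ independent and generic. Put $u=a+tb$ and $v_j=(u+b_j)^*$. Lemma~\ref{hua} gives
\[ v_j(h_{a+b_j}-t^2h_b)=a+b_j-tb,\qquad v_jh_u=u-b_j+v_jh_{b_j}. \]
Reduce modulo $\m$. The operator in the first equation becomes invertible, as its determinant is a non-zero polynomial in $\bar t$. So $\bar v_j$ is a rational function of $\bar t$. The $v_j$ are independent and generic, so the $\bar v_j$ form a basis of $\bar U$. The second equation then shows that $\bar h_u=\rho(\bar t)$, for a rational map $\rho$ whose coefficients depend only on $a$, $b$ and the $b_j$.

The elements $\rho(s)^{-1}\rho(s')$ generate a connected algebraic group. A sufficiently long product of them, with independent generic arguments, has full Morley rank in that group and lies in $\bar C$. A connected linear algebraic group is generated by copies of $K^+$ and $K^*$, so it has no proper definable subgroup of finite index. Hence the whole group lies in $\bar C$, and so in $\Gamma$.

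For independent generic $t,t'$, the elements $a+tb$ and $a+t'b$ are independent and generic. Therefore $xy$ maps into $\Gamma$ for a generic pair $(x,y)\in J^2$. By conjugation this holds whenever $y$ is generic over $x$. Writing $xy=(xz)(zy)$, we get it for all pairs.

In particular $\Gamma$ contains the scalars $\bar h_{re}=\bar r^2$. Since $\bar C$ has Pr\"ufer 2-rank at most one, the scalars form a maximal torus of $\Gamma$. This torus is central, which gives the last assertion.
\end{proof}

\begin{proposition}\label{split}
If $\sigma(G)=1$, then $L\cong\PSL_2(K)$ and $G=L\times Q$.
\end{proposition}

\begin{proof}
Let $\Delta$ be the normal subgroup of $C$ generated by the products $xy$ with $x,y\in J$. By Lemma~\ref{polar}, every $a\in U^\times$ has the form $e^k$ with $k\in wJ\subseteq\Delta$, and then $a^*=e^{k^{-1}}$. So $\Gamma$ has a generic orbit on $\bar U$, and $\bar U/[\bar U,\Gamma_u]$ has dimension one. This gives an $R$-linear surjection $\lambda:U\to K$ and a character $\psi$ of $C$ with
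\[ \lambda(e)=1,\qquad\lambda(a^c)=\psi(c)\lambda(a),\qquad\lambda(a^*)=\lambda(a)^{-1}\quad(a\in U^\times). \]
Each $\m^jU/\m^{j+1}U$ is a quotient of a sum of copies of $\bar U$. So $\Delta$ acts through $\psi$ on every composition factor of the $R[\Delta]$-module $U$.

Suppose that $\ker\lambda\ne0$. Then
\[ U_1=\{v\in\ker\lambda : \m v=0\text{ and }v^k=\psi(k)v\text{ for all }k\in\Delta\} \]
is non-zero and $C$-invariant. For $v\in U_1$, the automorphism $a\mapsto a+\lambda(a)v$ commutes with $\Delta$, so it preserves the generic orbit $U^\times$. Thus $e+v=e^k$ for some $k\in wJ$. As $\psi(k)=1$, the element $k$ fixes $v$, and $(e+v)^*=e^{k^{-1}}=e-v$. Conjugating by the elements of $wJ$, we obtain
\begin{equation}\label{deriv} (a+v)^*=a^*-\lambda(a)^{-2}v\qquad(a\in U^\times,\ v\in U_1). \end{equation}

The group $G_0=\langle U,U^w\rangle$ is normal in $G$. Let $E$ consist of its elements which act on generic points as $a\mapsto a+f(\lambda(a))$, for some definable $f:K\to U_1$. Then $E$ is a subgroup containing $U_1$. It is normalized by $U$ and $C$, and by \eqref{deriv} also by $w$. Its derived group fixes generic points and is normal in $G$, so it acts trivially on $Y$. The kernel of the action on $Y$ lies in $P\cap P^w=C$, so it centralizes $U$ and hence $G_0$. Thus $E$ is a non-trivial nilpotent normal subgroup, contrary to $\sigma(G)=1$.

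So $\lambda$ is injective. Then $U=A$ and $R=K$, and $L=G_0$ is normal with trivial center. All involutions lie in $L$, so $C\le LQ$ by Lemma~\ref{polar}. Hence $G=L\times Q$.
\end{proof}

\section{Recognition}\label{secM}

It remains to prove $(*)$, for which we must produce a weight. The residue map $R^*\to K^*$ need not split definably. We therefore fix a definable subgroup $T\le R^*$ which is minimal subject to mapping onto $K^*$. By minimality, $T$ is connected and divisible. It contains the 2-torsion of $R^*$.

\begin{lemma}\label{T}
Let $X$ be an abelian group with a finite definable series whose factors are definable quotients of $K^+$. Then every definable homomorphism $T\to X$ is trivial.
\end{lemma}

\begin{proof}
In positive characteristic, $X$ has finite exponent and the claim is clear. In characteristic zero, a non-trivial homomorphism would yield a surjection $\phi:T\to K^+$, by Fact~\ref{rings}. If $\phi$ is non-zero on $T\cap(1+\m)$, then it maps that group onto $K^+$. So $\ker\phi$ maps onto $K^*$, against minimality. Otherwise $\phi$ induces a surjection $K^*\to K^+$. Its kernel is finite by rank, yet contains all roots of unity.
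\end{proof}

\begin{theorem}\label{star}
Every CD-group satisfies $(*)$.
\end{theorem}

\begin{proof}
Let $G$ be a counterexample of minimal rank. Finitely many of the groups $A_y$ generate $\langle A_y:y\in J\rangle$. After conjugating by a generic element of $C$, each of their indices is generic over a given $x$. So $[A_x,A_y]\ne1$ whenever $y$ is generic over $x$. By minimality $G=\langle L_x,L_y\rangle$ for such a pair, and in particular $G$ is perfect.

If $[A_x,A_y]$ were central, it would be trivial by Lemmas~\ref{beta} and~\ref{bilinear}. (By Lemma~\ref{polar}, any $y\in J$ has the form $x^m$ with $m\in J$.) So we may replace $G$ by the centerless group $G/Z(G)$. Then
\begin{equation}\label{disjoint} Q_x\cap Q_y=1\quad\text{whenever $y$ is generic over $x$.} \end{equation}

Let $x,m$ be independent and generic in $J$, and put $y=x^m$. Since $C/d(S)$ has no involutions, squaring in $C$ has finite fibers. As $xy=(xm)^2$, it follows that $y$ is generic over $x$. By \eqref{disjoint}, the element $\beta=\beta(r)$ of Lemma~\ref{beta} is unique. So $\beta:R^*\to C$ is a definable injective homomorphism.

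\medskip
\emph{Step 1: $\beta(T)=\kappa_m(T)$.}

Suppose first that no non-trivial element of $Q_x$ centralizes $\beta(T)$. Then $Z(L_x)=1$, so $C\cap L_x$ is central in $N_x$. For $t\in T$, the element $\kappa_x(t)^{-1}\beta(t)$ of $Q_x$ therefore centralizes $\beta(T)$, and is trivial. Thus $\kappa_x(T)=\beta(T)$ is inverted by both $x$ and $m$. Its centralizer contains $Q_x$ and the generic elements of $xJ$, so it contains $C$ by Lemma~\ref{polar}. Hence $\kappa_m(T)=\kappa_x(T)=\beta(T)$.

Now suppose that some $v\in Q_x\setminus\{1\}$ centralizes $\beta(T)$. Since $v^m\in Q_y$, \eqref{disjoint} shows that $m$ does not invert $v$. Write $v=qk$ as in Lemma~\ref{polar}, with $m$ in place of $w$. Then $q\in Q_m$ is non-trivial. It centralizes $\beta(T)$, because $v$, $v^m$ and $S$ do. So $M=C_G^\circ(q)$ is a proper CD-subgroup containing $L_m$ and $\beta(T)$. By minimality, \S\ref{secI} applies to $M$, with the same ring $R$.

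Let $U_M$ be the resulting module. Each $\beta(t)$ is inverted by $m$, so it is a product of two elements of $J\cap M$. By Proposition~\ref{eigen}, it acts on $U_M$ as a scalar plus a nilpotent endomorphism. Hence $R$ and $\beta(T)$ generate a commutative local ring $R'$ of endomorphisms of $U_M$, with residue field $K$. It has finite length over $R$, so it is definable. If $\m'$ is its maximal ideal, then $R'^*/T$ is a quotient of $1+\m'$. By Lemma~\ref{T}, $\beta(T)$ acts on $U_M$ by scalars from $T$.

In particular $\beta(T)\le N_m$. As $m$ inverts $\beta(t)$, we have $\beta(t)=\kappa_m(\theta_m(\beta(t)))$. So $\theta_m\circ\beta$ is an injective definable endomorphism of the connected group $T$. It is therefore surjective, which proves Step~1.

\medskip
By conjugation, $\kappa_z(T)$ is a definable connected group for every $z\in J$. Moreover, if $z'$ is generic over $z$, then $\kappa_z(T)\le N_{z'}$ and $\theta_{z'}(\kappa_z(T))=T$. Put
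\[ F=\langle\kappa_z(T):z\in J\rangle. \]
This is a definable connected normal subgroup of $C_G(i)$ containing $S$. Finitely many of the $\kappa_z(T)$ generate it. So $F\le N_z$ and $\theta_z(F)=T$ for generic $z$, and hence for all $z\in J$. By \eqref{disjoint}, $F$ embeds in $T\times T$, so it is abelian. Thus
\[ F=\kappa_z(T)\times E_z,\qquad\text{where }E_z=F\cap Q_z, \]
and $E_z$ is connected. Let $\chi_z:F\to K^*$ be the reduction of $\theta_z$ modulo $\m$.

\medskip
\emph{Step 2: $\chi_z$ does not depend on $z$.}

It suffices to show that $\chi_x=\chi_y$ for our generic pair. These characters agree on $\beta(T)$, and $F=\beta(T)E_x$. So if they differ, then $\chi_y$ is non-trivial on $E_x$. Assume this, and take $f\in E_x$ generic over $x$. Then $\chi_z(f)\ne1$ for $z$ generic over $x,f$.

Consider the CD-group $M=C_G^\circ(f)$, which contains $L_x$, and put $n_0=\rk(J\cap M)$. Since $d(f)$ has no involution, Lemma~\ref{hull} shows that $f$ is not generic in $F$. Therefore
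\[ n_0\ge\rk(x/f)=n+\rk(E_x)-\rk(f)>n-\rk(T). \]
Also $n_0\ge\rk(J\cap L_x)=\rk(R)\ge\rk(T)$. Hence
\begin{equation}\label{big} 2n_0>n. \end{equation}

Now take $g\in M$ and $c\in C$ independent and generic over $x,f$. Put $z=w^c$ and $a=e^c\in A_z$, and consider the involutions $p=i^g$ and $r=i^{ag}$. We claim that $p$ is definable from $r$ and $f$.

The element $f$ commutes with $i$ and $g$, and it acts on $A_z$ by a scalar $\mu$ such that $\mu-1$ is a unit. So $rr^f=(2(\mu-1)a)^g$ is a generator of the $R$-module $A_z^g$. The group $d(S^a)$ acts on $A_z$ as $d(S)$ does, and the image of $d(S)$ generates $R$. Consequently $A_z^g$ is the smallest definable subgroup which contains $rr^f$ and is normalized by $S_r$. Finally, $p$ is the only element of the coset $rA_z^g=pA_z^g$ which commutes with $f$. This proves the claim.

By Lemma~\ref{generic} applied to $M$, we have $\rk(p/f)=2n_0$. Also $\rk(r/g,f)=\rk(a/g,f)=n$. So
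\[ 2n=\rk(I)\ge\rk(r/f)\ge2n_0+n, \]
contradicting \eqref{big}. This proves Step~2.

\medskip
The common character $\chi:F\to K^*$ is surjective, injective on $S$, and invariant under $C$. Computing it as $\chi_w$, we see that $w$ inverts it. So $\chi$ is a weight on $G$. A composition series of $R$ shows that every $A_z$ is a $\chi$-group. By Theorem~\ref{commute}, $G$ satisfies $(*)$ after all.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The involutions of $G$ are conjugate, and they generate a subgroup which is not solvable, as one sees in $L$. So $\sigma(G)$ has no involutions, and $G/\sigma(G)$ is a CD-group with trivial solvable radical. Apply Theorem~\ref{star} and Proposition~\ref{split} to it.
\end{proof}

\section{Applications}\label{secApp}

In \cite{Bu04}, a signalizer functor serves to assemble normal subgroups of different involution centralizers into one subgroup without involutions. For CD-groups we reach a conclusion of that kind in 2-rank two, with no solvability assumption.

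\begin{corollary}
In a CD-group, the derived subgroups of the groups $C_G^\circ(p)$, for $p\in I$, generate a definable normal subgroup without involutions.
\end{corollary}

\begin{proof}
The map from $G$ onto $\PSL_2(K)$ has no involutions in its kernel, and it sends each $C_G^\circ(p)$ into a torus.
\end{proof}

We may also allow $\PSL_2$ to act from outside.

\begin{corollary}
Let $H=\PSL_2(K)$, with $K$ infinite of characteristic not 2, act on a connected group $N$ without involutions, with $N\rtimes H$ of finite Morley rank. Let $S$ be a maximal 2-torus of $H$, with involution $i$. If $S$ centralizes $C_N(i)$, then $[N,H]$ is solvable. In particular, the action is trivial if $N$ is simple.
\end{corollary}

\begin{proof}
The group $G=N\rtimes H$ is a CD-group. In $G/\sigma(G)$, the image of $H$ is generated by involutions, so it lies in the factor $\PSL_2$. The image of $N$ is normal and has no involutions, so it lies in $D$. Hence $[N,H]\le\sigma(G)$.
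\end{proof}

This is a special case of the restriction on automorphisms assumed in \cite{BC22}, and of Problem~12 of \cite{BB24}.

A simple counterexample to the full Gorenstein--Walter statement must now have $S$ acting non-trivially on $C_G^\circ(i)$. Our argument does not treat that case. Lemma~\ref{beta} depends on the involutions $wh$ all having the same centralizer in $C$, and we obtained this from the centrality of $S$.

\section{Appendix}

We prove the case which starts the induction. From the body of the paper we use only Lemmas~\ref{polar}, \ref{hull} and~\ref{generic}, and the material preceding them.

\begin{theorem}\label{base}
Let $G$ be a centerless CD-group with $G=d(S\cup S_w)$. Then $G$ is definably isomorphic to $\PGL_2(R)$, for a definable connected commutative local ring $R$ in which $2$ is a unit. The isomorphism may be chosen so that $C$ is the diagonal group $R^*$, $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and $d(S)$ generates $R$ additively.
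\end{theorem}

\begin{proof}
Here $Q=1$, so $w$ inverts $C$ by Lemma~\ref{polar}. Thus each $C_p$ is abelian of rank $n$, the set $J_p$ is a coset of $C_p$ whose elements invert $C_p$, and $\rk(G)=3n$. By Lemma~\ref{hull} and a rank count, a generic $g\in G$ has $S_p\le d(g)$ for a unique involution $p=p(g)$. Moreover $g$ is generic in $C_G(g)=C_p$ over $p$.

\medskip
\emph{Incidence.} A \emph{path} is a sequence $p_0,\dots,p_k$ in $I$ with $p_{j+1}\in J_{p_j}$. The paths of length $k$ form a set of rank $(k+2)n$ and degree one, closed under reversal. By Lemma~\ref{generic}, in a generic path $p_{j+2}$ is generic over $p_0,\dots,p_j$, and $p_{j+1}=p_j\times p_{j+2}$. A generic path $p,a,b,q$ shows the following.
\begin{itemize}
\item[$(\dagger)$] If $(p,q)$ is a generic pair and $a$ is generic in $J_p$ over $p,q$, then $b=a\times q$ is generic in $J_q$ over $p,q$, and $a=p\times b$.
\end{itemize}

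For $g,h\in G$, write $g\perp h$ if $g^{-1}h$ is an involution. If $S_p\le d(g^{-1}h)$, call $gC_p$ the \emph{line} through $g$ and $h$. Translations and inversion preserve $\perp$ and lines. If $k\perp g$ and $k\perp h$, then $g^{-1}k$ inverts $g^{-1}h$ and so lies in $J_p$. Hence $k$ is perpendicular to the whole line.

For independent generic $g,h$, the only element perpendicular to $1,g,h$ is therefore $p(g)\times p(h)$. By translation, any three independent generic elements have a unique common perpendicular.

\medskip
\emph{Addition.} Let $g,h$ be independent and generic. Put
\[ p=p(g),\qquad p'=p(h),\qquad z=p\times p',\qquad a=gz,\qquad a'=hz. \]
Then $a,p,z,p',a'$ is a generic path. So $(a,z,a')$ is generic in $I^3$ and interdefinable with $(g,h)$.

Put $u=pz$ and $u'=p'z$. Each of $(u,u')$, $(p,u')$ and $(p',u)$ is a generic pair, interdefinable with $(p,p')$. By $(\dagger)$, the involutions $b=a\times u'$ and $b'=a'\times u$ are independent and generic in $J_{u'}$ and $J_u$ over $p,p'$, and they determine $a,a'$. So $u',b,c,b',u$ is a generic path, where $c=b\times b'$. Define
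\[ g\oplus h=cz. \]
Right multiplication by $z$ shows that $g\oplus h$ is the unique common point of the line through $g,p(h)$ and the line through $h,p(g)$. Thus $\oplus$ is commutative, and is preserved by conjugation and by inversion. Since $b=u'\times c$ and $b'=u\times c$, we also have
\begin{equation}\label{recover} \text{$g$ and $h$ are definable from $p(g)$, $p(h)$ and $g\oplus h$.} \end{equation}

By $(\dagger)$ for the pair $(z,a)$, the involution $b$ is generic in $J_a$ over $z,a$, and $u'=z\times b$. Also $c$ is generic in $J_b$ over $z,a,b$. Hence $b=a\times c$, and $(a,z,c)$ is generic in $I^3$ and interdefinable with $(g,h)$. So $(g,g\oplus h)$ is a generic pair, has the same associated involution $z$, and determines $h$.

To check associativity, let $g_1,g_2,g_3$ be independent and generic, with $p_j=p(g_j)$. Put $q_1=p_2\times p_3$, and define $q_2,q_3$ cyclically. Then $p_3=q_1\times q_2$, and cyclically, so the $q_j$ are independent and generic. Put
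\[ z_j=p_j\times q_j,\qquad k_j=\bigl((g_jz_j)\times q_j\bigr)z_j\in C_{q_j}. \]
Then $k_j$ is perpendicular to $g_j$ and to every element of $J_{q_j}$. By $(\dagger)$, $k_j$ and $g_j$ are interdefinable over $p_1,p_2,p_3$. So the $k_j$ are independent and generic.

Let $s=(g_1\oplus g_2)\oplus g_3$. Since $k_1$ is perpendicular to $g_1$, $p_2$ and $p_3$, it is perpendicular to $g_1\oplus g_2$, and then to $s$. Likewise $k_2\perp s$. Finally $p(g_1\oplus g_2)\in J_{q_3}$, so $k_3\perp s$. Thus $s$ is the common perpendicular of the $k_j$. It is symmetric in $g_1,g_2,g_3$, which gives associativity.

By Hrushovski's group chunk theorem \cite[Theorem 5.23]{Po87}, a generically associative and cancellative operation on a stationary type is the generic law of a connected group. So there are a definable connected abelian group $W$ and a definable generic bijection $\phi:G\to W$ with $\phi(g\oplus h)=\phi(g)+\phi(h)$. Conjugation induces a definable action of $G$ on $W$. Inversion induces an automorphism $\nu$ commuting with this action.

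The equation $\phi(g^k)=\phi(g)^k$ holds whenever both $g$ and $g^k$ are generic. To see this, compare both with a conjugate of $g$ by an independent generic element. Hence the stabilizer of $\phi(g)$ is $C_{p(g)}$.

\medskip
\emph{The module $W$.} Suppose that $G$ fixes $v\in W$. For $g,h$ independent and generic over $v$, the pair $(\phi(g)+v,\phi(h)-v)$ is generic. It has the same sum and the same stabilizers as $(\phi(g),\phi(h))$. By \eqref{recover}, $v=0$. Since 2-tori centralize the involutions of $W$, it follows that $W$ has no involutions.

Fix a generic involution $z$. We saw that if $g,h$ are independent and generic in $Iz$ over $z$, then so are $g,g\oplus h$. So $\phi$ carries the generic type of $Iz$ to that of a connected subgroup $W^z$ of rank $2n$. As $z$ inverts the elements of $Iz$, it acts on $W^z$ as $\nu$.

We claim that $C_z$ acts trivially on $W/W^z$. Let $c\in C_z$, and let $g$ be generic over $z,c$. As in the construction of $k_j$, there is $k\in C_z$, definable from $g,z$, with $k\perp g$. By rank, $g$ is generic in $kI$ over $z,c,k$, and so is $g^c$. Let $h$ be generic in $Iz$ over all of these. Then $k\perp p(h)$, so $g\oplus h\in kI$, and $g\oplus h$ is generic there by rank. Thus $\phi$ sends the generic type of $kI$ into a single coset of $W^z$. This coset contains both $\phi(g)$ and $\phi(g)^c$, which proves the claim.

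Now $z$ acts trivially on $C_W(\nu)\cap W^z$, and on $C_W(\nu)$ modulo that subgroup. As $W$ has no involutions, $z$ centralizes $C_W(\nu)$. The conjugates of $z$ generate $G$, so $C_W(\nu)=0$ and $\nu=-1$. Therefore $W=C_W(z)\oplus W^z$. So $C_W(z)$ is connected of rank $n$ and is centralized by $C_z$. Its generic elements are the $\phi(g)$ with $g$ generic in $C_z$, so their stabilizer is exactly $C_z$. By conjugation, these statements about $C_W(z)$ hold for every involution.

\medskip
\emph{The ring.} Write $i_1=i$, $i_2=w$, $i_3=iw$, and put $S_j=S_{i_j}$ and $W_j=C_W(i_j)$. Since $G$ centralizes $W_1\cap W_2$, we have $W=W_1\oplus W_2\oplus W_3$. Choose $\rho_j\in S_j$ of order four. It fixes $W_j$ pointwise and exchanges the other two summands.

Take $v$ generic in $W_2$, and put $N=[v,d(S_1)]$. This is a definable connected group containing $-2v$, and hence $v$. So the commutative ring $\tilde R$ of endomorphisms of $N$ generated by $d(S_1)$ is identified with $N$ by $r\mapsto vr$. It is definable by Fact~\ref{basic}(4).

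Let $R$ be the subring fixed by $i_2$. Then $R$ is connected, $2$ is a unit of $R$, and $\tilde R=R\oplus R\rho_1$ with $\rho_1^2=-1$. Also $vR\le W_2$, so $\rk(R)\le n$. Each $s\in d(S_1)$ is inverted by $i_2$, so it acts as $\alpha+\alpha'\rho_1$ with $\alpha,\alpha'\in R$ and $\alpha^2+\alpha'^2=1$.

Identify
\[ vR\oplus vR\rho_1\oplus vR\rho_1\rho_2\ \le\ W_2\oplus W_3\oplus W_1 \]
with $R^3$. The group $d(S_1)$ acts by rotations in the first two coordinates and fixes the third. Its conjugate $d(S_3)=d(S_1)^{\rho_2}$ acts by rotations in the first and third coordinates and fixes the second. These two groups generate $G$, since $S_2=S_3^{\rho_1}$. So we obtain a definable homomorphism $G\to\SO_3(R)$.

Its kernel fixes $v$, so it lies in $C_w$. Being normal, it also lies in $C$, so it is trivial. By Fact~\ref{rings}, $R$ contains a square root $\iota$ of $-1$. Hence $\SO_3(R)\cong\PGL_2(R)$, a connected group of rank $3\rk(R)\le3n=\rk(G)$. Our homomorphism is therefore onto, and $R$ is local because $G$ has Pr\"ufer 2-rank one.

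The rotation $\alpha+\alpha'\rho_1$ corresponds to the diagonal element $\alpha+\alpha'\iota\in R^*$. As $d(S)$ generates $\tilde R$ additively, its image generates $R$ additively. The centralizer of $S$ is the diagonal group. Finally $w$ inverts that group, so conjugation by a diagonal element puts $w$ in the stated form.
\end{proof}

\end{document}
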